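\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\Hs}{\mathcal H^s}\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{cap}\DeclareMathOperator{\supp}{supp}

\title[Dimension drop and quasiconformal maps]{Failure of dimension drop for harmonic measure in every quasiconformal class below codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\ge3$ and $n-2<s<n-1$. We prove that every uniformly perfect compact set $E\subset\R^n$ of Assouad dimension less than $s$ is carried by a quasiconformal homeomorphism of $\R^n$ onto an $s$-Ahlfors regular set whose harmonic measure is comparable to $\Hs$. This classifies, up to quasiconformal equivalence, the regular sets of dimension other than $n-1$ with that property. In particular, for each $1<s<2$, the circle and every other one-dimensional continuum has such a copy in $\R^3$. The proof alternates two deformations, one which shields the set from Brownian motion and one which exposes it.
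\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K\subset\R^n$ be a nonpolar compact set and let $\Omega$ be the unbounded component of its complement. Harmonic measure $\omega^z$ is the distribution of the first point of $K$ hit by Brownian motion started at $z\in\Omega$. After normalization it converges, as $z\to\infty$, to the equilibrium probability measure $\omega^\infty$ of $K$. By Harnack's inequality all these measures are comparable. One speaks of \emph{dimension drop} when they are carried by a set of Hausdorff dimension smaller than that of $K$.

In the plane, harmonic measure has dimension at most $1$, by Jones and Wolff \cite{JW}, and exactly $1$ when $K$ is connected, by Makarov \cite{Mak}. For $n\ge3$ its dimension can exceed $n-1$ \cite{Wol} but stays away from $n$ \cite{Bou}; see \cite{ABG} for explicit bounds and open problems. Dimension drop on self-similar Cantor sets goes back to Carleson \cite{Car}.

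The set $K$ is \emph{$s$-Ahlfors regular} if $\Hs(K\cap B(x,r))\approx r^s$ for $x\in K$ and $0<r<\diam K$. We are interested in regular sets for which dimension drop fails in the strongest sense:
\begin{equation}\label{eq:main}
C^{-1}\Hs(F)\le\omega^\infty(F)\le C\,\Hs(F),\qquad F\subset K\text{ Borel}.
\end{equation}
This is impossible for $s\le n-2$, since $K$ is then polar. It is also impossible for $s>n-1$, where Azzam \cite{Azz} proved that the dimension always drops. Just below $n-1$, the dimension drops under non-flatness assumptions \cite{Azz,CT} and for subsets of hyperplanes \cite{Tol}.

Volberg \cite{Vol} conjectured that \eqref{eq:main} cannot hold in the plane for $s<1$. David, Jeznach and Julia \cite{DJJ} found counterexamples of small dimension, and examples in $\R^n$ for $s$ close to $n-2$. Recently Cai, Jeznach and Tolsa reached every $s<1$ in the plane \cite{CJT} and every $s<1/2$ on a line \cite{CJT2}. All these examples are specially built Cantor sets, or products of such sets with spheres. The constructions move isolated clusters independently of each other, which cannot be done for a curve or a carpet. In view of Makarov's theorem, one may ask whether connectedness, or some finer feature of the shape of a set, forces dimension drop when $n-2<s<n-1$.

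We show that no quasiconformally invariant feature does. Recall that a set $E$ with more than one point is \emph{uniformly perfect} if, for some $A$, it meets $B(x,r)\setminus B(x,r/A)$ whenever $x\in E$ and $0<r<\diam E$. The \emph{Assouad dimension} $\dim_AE$ is the infimum of those $t$ for which $E\cap B(x,R)$ can always be covered by $C_t(R/r)^t$ balls of radius $r\le R$. An $s$-Ahlfors regular set is uniformly perfect and has Assouad dimension $s$.

\begin{theorem}\label{thm:main}
Let $n\ge3$, let $E\subset\R^n$ be compact and uniformly perfect, and let
\[
\max\{n-2,\dim_AE\}<s<n-1.
\]
There is a quasiconformal homeomorphism $f$ of $\R^n$ such that $K=f(E)$ is $s$-Ahlfors regular and satisfies \eqref{eq:main}. One can take $f$ uniformly close to the identity, and equal to it outside any given neighborhood of $E$.
\end{theorem}

The hypotheses are essentially necessary. Let $\dim_{QC}E$ be the infimum of $\dim_Af(E)$ over all quasiconformal homeomorphisms $f$ of $\R^n$.

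\begin{corollary}\label{cor:class}
Let $E\subset\R^n$ be compact, $n\ge3$. Some quasiconformal image of $E$ is $s$-Ahlfors regular and satisfies \eqref{eq:main}, for some $s\ne n-1$, if and only if $E$ is uniformly perfect and $\dim_{QC}E<n-1$. In that case these values of $s$ form an interval with endpoints $\max\{n-2,\dim_{QC}E\}$ and $n-1$.
\end{corollary}

\begin{corollary}\label{cor:top}
\begin{enumerate}
\item[(a)] For $n\ge3$ and $n-2<s<n-1$, there is an $s$-Ahlfors regular quasiconformal image of $\mathbb S^{n-2}$ in $\R^n$ satisfying \eqref{eq:main}.
\item[(b)] Let $1<s<2$. A metric continuum is homeomorphic to an $s$-Ahlfors regular subset of $\R^3$ satisfying \eqref{eq:main} if and only if its topological dimension is $1$.
\item[(c)] Every compact, doubling, uniformly perfect metric space is quasisymmetric to an Ahlfors regular subset of some $\R^n$ satisfying \eqref{eq:main}.
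\end{enumerate}
\end{corollary}

In the plane, the uniformly perfect compact sets with $\dim_AE<1$ form a single quasiconformal class \cite{Luu,Mac}. So the planar case of Theorem~\ref{thm:main} amounts to the theorem of \cite{CJT}. We do not decide the endpoint $s=\dim_AE$. In particular, we do not know whether $f$ can always be bi-Lipschitz when $E$ is already $s$-Ahlfors regular.

\subsection*{Idea of the construction}
Let $u$ be harmonic off $K$, zero on $K$, and equal to $1$ at infinity. It suffices to arrange that $\sup_{B(x,r)}u\approx r^\alpha$ for $x\in K$, where $\alpha=s-(n-2)\in(0,1)$. To pass from a scale $r$ to a much smaller scale $\delta r$ we use one of two deformations.

The first pulls small pieces of the set out to a smooth hypersurface surrounding it. They form a screen, and $u$ decays almost linearly. The second presses the set onto the walls of a grid and folds it into narrow ribbons along $(n-2)$-dimensional edges. Then $u$ decays more slowly than $r^\alpha$. We use the first where $u$ is too large and the second elsewhere.

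The main difficulty is to control the distortion \emph{on the set} independently of $\delta$, although the set may be highly connected and knotted. A third deformation then brings this distortion back to a fixed value, so that it does not accumulate.

Correcting the potential one generation at a time is the method of \cite{DJJ}, and the screens extend the circular configurations of \cite{CJT}. We also use the radial projections of Federer and Fleming \cite{FF}, branching maps like those of Gehring and V\"ais\"al\"a \cite{GV}, and the Lov\'asz local lemma, which was applied to embeddings of doubling spaces in \cite{NN}. The third deformation combines Nash--Kuiper corrugations \cite{Nas,Kui}, in the spirit of David and Toro \cite{DT}, with the principle that derivatives can be changed freely on unrectifiable sets (compare \cite{Bat}).

\subsection*{Organization of the paper}
Section~\ref{sec:not} fixes notation. The three deformations are built in Sections~\ref{sec:fold}--\ref{sec:screen} and assembled in Section~\ref{sec:ind}. Section~\ref{sec:pot} contains the potential theory. In Section~\ref{sec:end} we place the screens and prove the results above.

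\section{Thin sets and regular maps}\label{sec:not}

\subsection{Parameters and notation}
Fix $E$ and $s$ as in Theorem~\ref{thm:main}. Choose $t_0$ and $\eps>0$ with
\[
\max\{n-2,\dim_AE\}<t_0,\qquad t_0+4\eps<s<n-1-5\eps.
\]
Put $\alpha=s-(n-2)$ and $\tau=t_0+3\eps-(n-2)$. Then
\begin{equation}\label{eq:exp}
0<\tau<\tau+\eps<\alpha<1-5\eps.
\end{equation}
Constants $C,c$ may depend on these data and on the constants in the hypotheses of each statement. Until Section~\ref{sec:end}, \emph{they do not depend on the small parameter $\delta$} unless written $C(\delta)$.

We write $X(r)$ for the closed $r$-neighborhood of $X$, $d_H$ for Hausdorff distance, and $N(X,r)$ for the least number of balls of radius $r$ covering $X$. The union of the boundaries of the unit lattice cubes is denoted by $\Sigma$, and the union of their $(n-2)$-dimensional faces by $\Sigma'$.

A set $X\subset\R^q$ is \emph{$(A,t)$-thin on $[\delta,\ell]$} if
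\[
N(X\cap B(x,R),r)\le A(R/r)^t\qquad(x\in\R^q,\ \delta\le r\le R\le\ell).
\]
If $t<q$, a volume count shows that each ball of radius $R\in[C\delta,\ell]$ then contains a \emph{hole}, that is, a ball of radius $cR$ missing $X$. We say \emph{thin below $\ell$} if the bound holds for all $0<r\le R\le\ell$. We call $X$ \emph{$A$-perfect below $\ell$} if it meets $B(x,r)\setminus B(x,r/A)$ for $x\in X$ and $r\le\ell$.

\subsection{Regular maps}
Diffeomorphisms are $C^\infty$, and the support of a diffeomorphism is the closure of the set of points it moves. The \emph{distortion} of a matrix $P$ is $H(P)=\|P\|\|P^{-1}\|$, and $H(F)=\sup_xH(DF(x))$. A \emph{move of size $r$} for $X$ is a diffeomorphism $h$ of $\R^n$ supported in $X(r)$ with $|h-\id|\le r$. Sizes add when moves are performed successively.

A diffeomorphism $F$ is \emph{$(L,\ell)$-regular at $x$} if, with $a=\|DF(x)\|$,
\[
H(DF(x))\le L,\qquad \|D^2F\|\le a^2/\ell\ \text{ on }B(x,\ell/a).
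\]
The scale $\ell$ is measured in the image and may always be decreased. There is no restriction on $a$. We call $F$ \emph{$(C,\delta)$-tame at $x$} if $\|DF(x)^{\pm1}\|\le C$ and $\|D^2F\|\le C/\delta$ on $B(x,\delta/C)$. Tame maps are regular at a scale comparable to $\delta$, and their compositions are tame. We use three elementary facts.

\begin{enumerate}
\item[(R1)] If $F$ is $(L,\ell)$-regular at $x$, then $\|DF(x)^{-1}DF-I\|\le1/2$ on $B=B(x,\ell/(2La))$. Hence $F/a$ is $2L$-bi-Lipschitz on $B$, the set $F(B)$ contains $B(F(x),\ell/(4L^2))$, and $F$ is $(3L,\ell/4)$-regular on $B$.
\item[(R2)] If moreover $G$ is $(L',\ell')$-regular at $F(x)$ and $a'=\|DG(F(x))\|$, then $G\circ F$ is $(LL',c\min\{\ell',a'\ell\})$-regular at $x$, with $c=c(L,L')$.
\item[(R3)] If $f$ is $(L,\ell)$-regular on $E$ and $\ell\le\diam f(E)$, then $f(E)$ is $(A,t_0)$-thin and $A$-perfect below $\ell$, with $A=A(L)$.
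\end{enumerate}
Here (R1) and (R2) follow from the mean value theorem and the chain rule, and (R3) follows from (R1) and the injectivity of $f$. All our scales will be much smaller than $\diam f(E)$, and we assume this tacitly.

All maps constructed in Sections~\ref{sec:fold}, \ref{sec:screen} and~\ref{sec:ind} also satisfy the crude global bound $H(F)\le C(\delta)$. This is immediate from their construction and is not repeated in the statements.

\section{General position, compression and folding}\label{sec:fold}

\subsection{General position}
For an $A$-Lipschitz map $g:\R^q\to\R^{q'}$, define the multiplicity of $X$ at scale $r$ by
\[
m_g(X,r)=\sup_zN\bigl(X\cap g^{-1}B(z,r),r\bigr).
\]
It changes by a bounded factor if $r$ does, or if $X$ is replaced by $X(Cr)$.

\begin{lemma}\label{lem:LLL}
Let $X\subset\R^q$ be compact, $w>0$, $M\ge2$ and $0<\kappa<1/2$. Suppose that for all $x\in X$ and all $z$,
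\[
N(X\cap B(x,w),w/M)\le\Lambda,\qquad |B(x,w)\cap g^{-1}B(z,w/M)|\le\theta w^q.
\]
Then there is a smooth $\psi:\R^q\to\R^q$, vanishing outside $X(2\sqrt q\,w)$, with $\|D^i\psi\|\le\kappa w^{1-i}$ for $i=0,1,2$ and
\[
m_g\bigl((\id+\psi)(X),w/M\bigr)\le C\kappa^{-q}\theta\Lambda\,m_g(X,w)+C\Lambda\log M.
\]
Here $C$ depends only on $q,q',A$.
\end{lemma}

\begin{proof}
Take $w=1$. Fix a bump function $\varphi$ equal to $1$ on $[-\frac12,\frac12]^q$ and supported in $(-1,1)^q$. Set $\psi=c\kappa\sum_kZ_k\varphi(\cdot-k)$, summing over those $k\in\Z^q$ whose bump meets $X$, where the $Z_k$ are independent and uniform in the unit ball. For $x\in X$, the point $x+\psi(x)$ lies in $B(x,1)$ and has density at most $C\kappa^{-q}$.

Let $X'$ be a maximal $1/M$-separated subset of $X$. For $z\in M^{-1}\Z^{q'}$, let
\[
Y_z=\#\{x\in X':|g(x+\psi(x))-z|\le(2A+1+\sqrt{q'})/M\}.
\]
The multiplicity to be estimated is at most $C\max_zY_z$. Only points with $|g(x)-z|\le C$ can be counted in $Y_z$, so $\mathbb EY_z\le C\kappa^{-q}\theta\Lambda\,m_g(X,1)$.

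Each unit lattice cube contributes at most $b=C\Lambda$ to $Y_z$. The cubes split into $2^q$ classes, within each of which the contributions are independent. A sum $Y$ of independent variables in $[0,b]$ satisfies $\mathbb Ee^{Y/b}\le e^{2\mathbb EY/b}$. Therefore
\[
\mathbb P(Y_z\ge2\mathbb EY_z+2^qb\Delta)\le2^qe^{-\Delta}.
\]
Since $g$ is Lipschitz, $Y_z$ and $Y_{z'}$ involve disjoint sets of variables $Z_k$ unless $|z-z'|\le C$. For given $z$ this leaves $CM^{q'}$ values of $z'$. Take $\Delta=C\log M$. The local lemma \cite[Chapter 5]{AS} says that finitely many events of probability at most $p$, each independent of all but $D$ others, can be avoided simultaneously if $ep(D+1)\le1$. This gives the result.
\end{proof}

\begin{lemma}\label{lem:GP}
Let $U\subset\R^q$ be a closed unit cube and let $X\subset U$ be compact and $(A,t)$-thin on $[\delta,1]$. Let $t<t'\le q$, and let $v>0$ satisfy $v(r)/v(\delta)\ge(r/\delta)^{t'}$ on $[\delta,1]$. Suppose that
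\[
m_g(\partial U,r)\le A,\qquad |U\cap B(x,R)\cap g^{-1}B(z,r)|\le AR^q\,\frac{v(r)}{v(R)}
\]
for $\delta\le r\le R\le1/A$, $x\in X(1/A)$ and all $z$. Then there is a diffeomorphism $\Psi$ supported in the interior of $U$ with
\[
|\Psi-\id|\le1/A,\qquad\|D\Psi-I\|\le\tfrac12,\qquad\|D^2\Psi\|\le C/\delta,\qquad m_g(\Psi(X),\delta)\le C.
\]
\end{lemma}

\begin{proof}
Assume $\delta\le1/A$, as otherwise $\Psi=\id$ works. Put $w_j=2^{j(j+1)/2}\delta$ and $\kappa_j=1/(10j^2)$. Let $J$ be the largest index with $w_J\le1/A$. Starting from $X_J=X$, define $X_{j-1}=(\id+\psi_j)(X_j)$, where $\psi_j$ comes from Lemma~\ref{lem:LLL} with $w=w_j$, $M=2^j$, $\kappa=\kappa_j$, applied to the part of $X_j$ at distance at least $3\sqrt q\,w_j$ from $\partial U$.

Since $\sum\kappa_j<1/5$, every partial composition satisfies the first three estimates. In particular the sets $X_j$ are uniformly thin. By the hypothesis on $\partial U$, the part of $X_j$ near $\partial U$ contributes at most $C2^{qj}$ to $m_{j-1}=m_g(X_{j-1},w_{j-1})$. Hence
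\[
m_{j-1}\le Cj^{2q}2^{jt}\frac{v(w_{j-1})}{v(w_j)}\,m_j+C2^{(q+1)j}.
\]
Also $m_J\le Cw_J^{-q}\le C2^{q(J+1)}$. Iterating,
\[
m_0\le\sum_{j\ge0}C^{j+1}(j!)^{2q}\,2^{-(t'-t)j(j+1)/2}\,2^{(q+1)(j+1)}\le C.\qedhere
\]
\end{proof}

\subsection{Compression onto the boundary of a cube}
Let $Q\subset\R^n$ be a closed unit cube containing a ball $B(p,2\sigma)$. The radial projection from $p$ onto $\partial Q$ is Lipschitz on $Q\setminus B(p,\sigma)$. We denote by $g$ a Lipschitz extension of it.

\begin{lemma}\label{lem:compress}
Let $X\subset Q\setminus B(p,2\sigma)$ be compact, with $m_g(X,\delta)\le A$. There is a diffeomorphism $F$, supported in the interior of $Q$ and $(C,\delta)$-tame on $X\cup\partial Q$, such that $|F-g|\le C\delta$ on $X$.
\end{lemma}

\begin{proof}
We may assume that $\delta$ is small. Take a cutoff $\chi$ equal to $1$ on $(X\cup Q^c)(\delta)$ and to $0$ outside $(X\cup Q^c)(2\delta)$, with $|\nabla^i\chi|\le C\delta^{-i}$. By hypothesis, each ray from $p$ meets $Q\cap\supp\chi$ in length at most $C\delta$. Let $\zeta$ increase from $0$ on $[0,\sigma/2]$ to $1$ on $[\sigma,\infty)$. For $|\xi|=1$, put $F(p+\rho\xi)=p+\widetilde\rho\,\xi$, where
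\[
\widetilde\rho=\rho+(1-\delta)\,\zeta(\rho)\int_\rho^\infty\bigl(1-\chi(p+r\xi)\bigr)\,dr.
\]
Then $\partial_\rho\widetilde\rho\ge\delta$ everywhere, and $\partial_\rho\widetilde\rho=1$ on $X\cup\partial Q$. By the length bound, the first derivatives of $\widetilde\rho$ in $(\rho,\xi)$ are $O(1)$ and the second are $O(1/\delta)$. Finally, if the ray leaves $Q$ at $\rho_0$ and $\sigma\le\rho\le\rho_0$, then
$\rho_0-\widetilde\rho=\int_\rho^{\rho_0}(\chi+\delta(1-\chi))\,dr\le C\delta$.
\end{proof}

\begin{corollary}\label{cor:flat}
Let $X\subset Q$ be compact and $(A,t)$-thin below $1$, with $t<n-1$. There is a diffeomorphism, supported in the interior of $Q$ and $(C,\delta)$-tame on $X\cup\partial Q$, which maps $X$ into $(\partial Q)(C\delta)$.
\end{corollary}

\begin{proof}
Choose a hole $B(p,4\sigma)\subset Q$. In $Q\setminus B(p,\sigma)$, the set $g^{-1}B(z,r)$ lies within $Cr$ of a line. Apply Lemma~\ref{lem:GP} with $v(r)=r^{n-1}$ and $1/A\le\sigma$, and then Lemma~\ref{lem:compress}.
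\end{proof}

\subsection{Folding a wall into a ribbon}

\begin{lemma}\label{lem:fold}
Let $W\subset\R^{n-1}$ be a closed unit cube, and let $Y\subset W$ be compact and $(A,t)$-thin on $[\delta,1]$, with $t<n-2+\tau$. Put $\eta=\delta^{1-\tau}$. There is a diffeomorphism, supported in the interior of $W\times[-1,1]$ and $(C,\delta)$-tame on $Y\times[-\delta,\delta]$, which maps this set into $(\partial W)(C\eta)\times[-C\delta,C\delta]$.
\end{lemma}

\begin{proof}
Again assume that $\delta$ is small. Choose a hole $B(p,4\sigma)\subset W\setminus Y$. By mollification there is a smooth function $b$ on $\mathbb S^{n-2}$, with $|\nabla b|\le C$ and $|\nabla^2b|\le C/\delta$, such that $p+b(\xi)\xi$ lies in $W$ at distance between $3\delta$ and $C\delta$ from $\partial W$. Write points of $W$ as
\[
x'=p+(1-y)\,b(\xi)\,\xi,\qquad -C\delta\le y\le1.
\]
Away from $p$ these coordinates are bi-Lipschitz with second derivatives $O(1/\delta)$. Also $Y(\sigma)\subset\{y\le y_0\}$ with $y_0=1-c$.

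\smallskip\noindent\emph{Step 1: general position.}
Let $\phi(y)=\dist(y,2\eta\Z)$, and let $g$ be a Lipschitz map equal to $(\xi,\phi(y))$ on $W\setminus B(p,\sigma)$. It satisfies the hypotheses of Lemma~\ref{lem:GP}, for large $A$, with
\[
v(r)=r^{n-2}\min\{r,\eta\},\qquad t'=n-2+\tau.
\]
Indeed, $v(r)/v(\delta)\ge(r/\delta)^{t'}$ holds with equality at $r=\delta$ and $r=1$, and $\log v$ is concave in $\log r$. Let $\zeta$ be an even cutoff supported in $(-1,1)$, equal to $1$ on $[-\frac12,\frac12]$ and nonincreasing on $[0,1]$. After applying $(x',x_n)\mapsto(x'+\zeta(x_n)(\Psi(x')-x'),x_n)$, we may assume that $m_g(Y,\delta)\le C$ and $Y\subset\{y\le y_0\}$.

\smallskip\noindent\emph{Step 2: pleating.}
In the $(y,x_n)$-plane, bend the strip $[0,y_0]\times[-\delta,\delta]$ into a serpentine. It runs back and forth above $[0,\eta]$, with consecutive runs $10\delta$ apart, joined by U-turns of size $O(\delta)$. This is realized by a diffeomorphism $\Theta$ supported in $(0,1)\times(-1,1)$, which is $(C,\delta)$-tame on the strip and satisfies there
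\[
|\Theta_1(y,x_n)-\phi(y)|\le C\delta,\qquad|\Theta_2|\le C\delta/\eta<\tfrac14.
\]
Apply $\Theta$ for each $\xi$, and let $X$ be the image of $Y\times[-\delta,\delta]$. It lies above $(\partial W)(C\eta)$. Since $m_g(Y,\delta)\le C$, each vertical line meets $X(2\delta)$ in length at most $C\delta$.

\smallskip\noindent\emph{Step 3: vertical compression.}
Let $\chi$ be a cutoff at scale $\delta$, as before, for the set $X\cup\{|x_n|\le\delta\}$. Let $\zeta_1$ be a cutoff supported in the interior of $W$ and equal to $1$ within $\delta$ of $\{y\ge0\}$. Keep $x'$ fixed and replace $x_n$ by
\[
x_n-(1-\delta)\,\zeta_1(x')\,\zeta(x_n)\int_0^{x_n}\bigl(1-\chi(x',r)\bigr)\,dr.
\]
The $x_n$-derivative is at least $\delta$. Points of $X$ with $y<0$ have $|x_n|\le\delta$, so the map is the identity within $\delta$ of them. Near the other points of $X$ we have $\zeta_1\zeta=1$. As in Lemma~\ref{lem:compress}, the map is tame on $X$ and sends $X$ into $\{|x_n|\le C\delta\}$.
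\end{proof}

\section{Correcting the distortion}\label{sec:reset}

\subsection{Corrugating a hyperplane}

\begin{lemma}\label{lem:corr}
For $\kappa>0$ there is a smooth $P:[0,1]\times\R^n\to\R^n$, $\Z^n$-periodic in $x$, with $P(0,\cdot)=0$, such that the matrix $J=I+D_xP(\theta,x)$ satisfies $H(J)\le1+\kappa$ and $\|J^{-1}\|\le1+\kappa$. Moreover $\|J^{-1}\|\le\kappa$ when $\theta=1$ and $x_n\in\Z$.
\end{lemma}

\begin{proof}
For small $\sigma>0$, consider the planar curve
\[
\gamma(x)=b\int_0^xe^{i\sigma\theta\sin2\pi r}\,dr,\qquad b^{-1}=\int_0^1\cos(\sigma\theta\sin2\pi r)\,dr.
\]
Then $\gamma(x)-x$ is $1$-periodic and $b=b(\theta)\ge1$, with $b(1)>1$. Let $\zeta$ be a cutoff equal to $1$ near $0$ and supported in $(-\frac12,\frac12)$. The map
\[
x+iy\longmapsto(1-\zeta(y))(x+iy)+\zeta(y)\bigl(\gamma(x)+iy\gamma'(x)/b\bigr)
\]
has derivative $I+O(\sigma)$. On $\{y=0\}$ its derivative is a rotation times $\operatorname{diag}(b,1)$. For $i<n$, let $\Phi^i$ be this map acting on $(x_i,x_n)$. Let $\Phi^n$ replace $x_n$ by $x_n+(b-1)\zeta(x_n)x_n$.

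On $\{x_n=0\}$ we have $D\Phi^i=O_i\Delta_i$. Here $\Delta_i$ multiplies the $i$-th coordinate by $b$, $O_i$ is a rotation of the $(x_i,x_n)$-plane, and $O_n=I$. Since $\Delta_i$ commutes with $O_{i'}$ for $i<i'$, the product $O_1\Delta_1\cdots O_n\Delta_n$ is $b$ times a rotation.

For integers $m,M$, let $G=\Phi_1\circ\dots\circ\Phi_{mn}$, where $\Phi_j(x)=M^{-j}\Phi^i(M^jx)$ and $i\equiv j\pmod n$. The map $\Phi_j$ is supported in, and preserves, $\Pi_j=\{|x_n|<M^{-j}\}$. Suppose $x\in\Pi_j\setminus\Pi_{j+1}$. The factors of index greater than $j$ do nothing, and the $j$-th has derivative $I+O(\sigma)$. For $l<j$, the $l$-th is evaluated in $\Pi_{l+1}$, where its derivative is $O_i\Delta_i+O(1/M)$ with $i\equiv l$. Thus at every point
\[
DG=b^kO\,(I+O(\sigma))+o(1)\qquad(M\to\infty),
\]
with $O$ a rotation and $0\le k\le m$. On $\{x_n=0\}$ we have $k=m$. Choose $\sigma$ small, then $m$ large, then $M$ large. Let $P$ be $G-\id$, repeated with period $1$ in $x_n$.
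\end{proof}

\subsection{Reducing the distortion on a grid}

\begin{lemma}\label{lem:step}
Let $f$ be $(L,\ell)$-regular on a compact set $X$. Suppose that each $x\in X$ belongs to $r\Sigma$ for every $r\in2^{\Z}$ with $r\le\ell/\|Df(x)\|$. Then there is a move $h$ of size $\ell$ for $f(X)$, with $H(h)\le C(L)$, such that $h\circ f$ is $(L',c(L)\ell)$-regular on $X$, where
\[
L'=\max\bigl\{3,\,(1-\tfrac1{20n})L\bigr\}.
\]
Moreover $\|Df\|\le\|D(h\circ f)\|\le C\|Df\|$ on $X$.
\end{lemma}

\begin{proof}
Let $\kappa$ be small, depending on $n$; the constants in $O(\kappa)$ depend only on $n$. For $x\in X$ put $\rho(x)=\kappa\ell/(L\|Df(x)\|)$ and $B_x=B(x,\rho(x))$. Then
\begin{equation}\label{eq:slow}
Df=Df(x)(I+O(\kappa))\quad\text{on }100B_x.
\end{equation}
In particular $\frac12\le\rho(x)/\rho(x')\le2$ whenever $10B_x$ meets $10B_{x'}$.

\smallskip\noindent\emph{Step 1: an almost conformal expansion of $X$.}
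Let $M$ be a large power of $2$, depending on $\kappa$. For $j\in\Z$ put
\[
X_j=\{x\in X:M^{1-j}\le\rho(x)<M^{n+1-j}\}.
\]
Take a cutoff $\theta_j$ equal to $1$ on $X_j(M^{1-j}/4)$, supported in $X_j(M^{1-j}/2)$, with $|\nabla^i\theta_j|\le CM^{i(j-1)}$. Let $P_j$ be the map of Lemma~\ref{lem:corr} for the hyperplanes $\{x_i\in\Z\}$, where $i\equiv j\pmod n$. Define
\[
G_j(x)=x+M^{-j}P_j(\theta_j(x),M^jx),\qquad G=\cdots\circ G_j\circ G_{j+1}\circ\cdots.
\]
We have $DG_j=I+D_xP_j+O_\kappa(1/M)$. On $2B_x$ at most $n+2$ factors differ from the identity, and they satisfy $\frac12M^{-n-1}\le M^{-j}/\rho(x)\le2/M$. So $G$ is supported in $\bigcup B_x$, and on $B_x$
\[
|G-\id|\le\kappa\rho(x),\qquad \|DG\|+\rho(x)\|D^2G\|\le C(\kappa),\qquad H(DG),\ \|DG^{-1}\|\le1+O(\kappa),
\]
where $DG^{-1}$ denotes the inverse matrix.

Each $x\in X$ belongs to $n$ consecutive sets $X_j$. By hypothesis, one of its coordinates $x_i$ lies in $M^{-j}\Z$ for all these $j$. Take the one with $j\equiv i$. The finer factors move $x$ by $O_\kappa(M^{-j-1})$, so the last assertion of Lemma~\ref{lem:corr} applies to $G_j$ up to an error $O_\kappa(1/M)$. Hence $\|DG^{-1}\|=O(\kappa)$ on $X$.

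\smallskip\noindent\emph{Step 2: changing the derivative.}
Put
\[
V_0=-\frac1{10}\,\frac{Df^{T}Df}{\operatorname{tr}(Df^{T}Df)}.
\]
By \eqref{eq:slow} and a Whitney partition of unity, there is a matrix field $V$ with $\|V\|\le\frac1{10}$, with $V=V_0+O(\kappa)$ on $X$, and with $\|D^iV\|\le C_n\rho(x)^{-i}$ on $B_x$. Let $R=G+V\,(G-\id)$. Then
\[
DR=\bigl(I+V-V\,DG^{-1}+O(\kappa)\bigr)DG.
\]
The first factor is within $1/3$ of $I$. So $R$ is a compactly supported local diffeomorphism, hence a diffeomorphism, and $H(R)\le3$. On $X$,
\[
D(f\circ R)=Df\,(I+V_0)\,(I+O(\kappa))\,DG.
\]
Let $a_1\ge\dots\ge a_n$ be the singular values of $Df$, and put $p_i=a_i^2/\sum_ka_k^2$. The singular values of $Df(I+V_0)$ are $a_i(1-p_i/10)$, in the same order. Its distortion is therefore at most $(1-(p_1-p_n)/10)\,a_1/a_n$. If $a_1/a_n\ge2$, then $p_1-p_n\ge3/(4n)$. For small $\kappa$ we get $H(D(f\circ R))\le L'$ on $X$. The other assertions, for $h=f\circ R\circ f^{-1}$, follow from \eqref{eq:slow} and the bounds on $G$ and $V$.
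\end{proof}

\subsection{Reducing the distortion on $E$}

\begin{proposition}\label{prop:reset}
There is $L_0$, depending only on $E$ and $t_0$, with the following property. If $f$ is $(L,\ell)$-regular on $E$, there is a move $h$ of size $\ell$ for $f(E)$, with $H(h)\le C(L)$, such that $h\circ f$ is $(L_0,c(L)\ell)$-regular on $E$.
\end{proposition}

\begin{proof}
Consider the maximal closed dyadic cubes $Q$ containing a point $x\in E$ with $\diam Q\le\ell/(100L\|Df(x)\|)$. They are finite in number, cover $E$, and have disjoint interiors. By (R1), $\diam Q\approx\ell/(L\|Df\|)$ on $Q$, so nearby cubes have comparable sizes. Also $f$ is $(3L,\ell/4)$-regular on each $Q$.

Let $X=\bigcup\partial Q$. Lemma~\ref{lem:step} applies to $X$ at the scale $c\ell/L$, and its hypotheses persist after each application. Apply it $C\log(3L)$ times, at least halving the scale each time. We obtain a move $h_1$ of size $\ell/2$ for $f(X)$ such that $h_1\circ f$ is $(3,c(L)\ell)$-regular on $X$, with derivative comparable in norm to $Df$. By (R1), $h_1\circ f$ is $(9,c(L)\ell)$-regular within distance $c(L)\diam Q$ of each $\partial Q$.

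In each $Q$, apply Corollary~\ref{cor:flat}, rescaled, to $E\cap Q$. Take $\delta=\delta(L)$ so small that the resulting map $F$ sends $E\cap Q$ into this neighborhood of $\partial Q$. The distortion of $F$ on $E$ is at most a constant $C_0$ which does not depend on $\delta$, and hence not on $L$. By (R2), $h_1\circ f\circ F$ is $(9C_0,c(L)\ell)$-regular on $E$. Take $L_0=9C_0$ and $h=h_1\circ f\circ F\circ f^{-1}$. Each $f(Q)$ meets $f(E)$ and has diameter at most $\ell/50$, so $h$ is a move of size $\ell$.
\end{proof}

We say that $f$ is \emph{standard at scale $\ell$} if it is $(L_0,\ell)$-regular on $E$.

\section{Screens}\label{sec:screen}

\subsection{One branching}
Fix $t<n-1$ and $0<\beta\le1/2$. Write $U=[-1,1]^n$, $B=B(0,\frac12)$ and $\mathbb H=\{x_n<0\}$. Let
\[
T_i(x)=\beta x+(\pm\tfrac12,\dots,\pm\tfrac12,0),\qquad1\le i\le2^{n-1}.
\]
Call a compact set $X\subset U\cap\mathbb H$ \emph{$A$-good} if it meets $B(0,\frac14)$, if $X\cap B$ is $(A,t)$-thin below $1$, and if the $A$-perfectness condition holds for the balls contained in $B$.

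\begin{lemma}\label{lem:branch}
For each $A$-good $X$ there is a diffeomorphism $\Phi$, supported in the interior of $U$ and taken from a finite list depending only on $n,A,t,\beta$, such that:
\begin{enumerate}
\item[(a)] $\Phi(x)_n\le-c$ for $x\in X\cap B$, and $\Phi(x)_n\le x_n$ for $x\in X\setminus B$;
\item[(b)] on each $T_i(B)$, the map $\Phi^{-1}$ is a contracting similarity into $B(0,\frac25)$;
\item[(c)] each set $U\cap T_i^{-1}\Phi(X)$ is $A$-good.
\end{enumerate}
\end{lemma}

\begin{proof}
We take $\Phi=\Phi_3\circ\Phi_2\circ\Phi_1$. The fixed map $\Phi_1$ moves points downward and is translation by $-e_n/100$ on $\overline B$. Let $B'=B(0,\frac13)$, and fix distinct points $y_i\in B'\cap\partial\mathbb H$.

Consider the closure, for $d_H$, of the family of all sets $\Phi_1(\overline{X\cap B})$. It is compact. Each member $X'$ lies in $\{x_n\le-1/100\}$, has $\mathcal H^{n-1}(X')=0$, and has infinitely many points in $B'$. We claim that for each $X'$ there are a small $\sigma>0$ and a diffeomorphism $\Phi_2$ supported in $B'$ such that
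\begin{equation}\label{eq:finger}
\Phi_2(X')\subset\mathbb H,\qquad\Phi_2(X')\cap B(y_i,\sigma/2)\ne\varnothing,\qquad\Phi_2^{-1}\text{ is an isometry on }B(y_i,\sigma).
\end{equation}

Taking nearest points to suitable points off $X'$, we find distinct $x_i\in X'\cap B'$, each on the boundary of an open ball missing $X'$. The set $(B'\cap\mathbb H)\setminus X'$ is connected. Since $n\ge3$, we can join $y_i$ to $x_i$ through it by disjoint smooth arcs, which start vertically and end along a radius of that ball.

Around such an arc, of length $l$, take tubular coordinates $(\rho,\xi)$, with $-4\sigma<\rho<l+4\sigma$ and $|\xi|<4\sigma$, which are isometric near both ends. For small $\sigma$, the half-space $\mathbb H$ is given in this tube by $\rho>0$, and $X'$ lies in $\{\rho\ge l-C\sigma^2\}$. Let $\Phi_2$ be supported in the tubes, keep $\xi$ fixed, and decrease $\rho$ by at most $l-\sigma/4$, with equality on $B(x_i,2\sigma)$. This gives \eqref{eq:finger}.

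The conditions \eqref{eq:finger} are open in $X'$. So finitely many pairs $(\Phi_2,\sigma)$ suffice, with $\Phi_2(X')\subset\{x_n\le-c\}$.

Finally, $\Phi_3$ slides the balls $B(y_i,\sigma)$ horizontally until they are centered at $T_i(0)$, and then expands them radially onto $T_i(B)$. It raises no point of $\mathbb H$. Since $B'\subset\Phi_1(B(0,\frac25))$, we get (a) and (b). Part (c) follows from (b) and \eqref{eq:finger}, because magnification preserves thinness and perfectness.
\end{proof}

\subsection{Spreading a set along a hypersurface}
A \emph{solid} is a compact set $S$ with smooth boundary such that $S\subset(\partial S)(1)$ and $\partial S$ has tangent balls of radius $c$ on both sides at every point.

\begin{proposition}\label{prop:screen}
Let $X$ be compact, $(A,t)$-thin and $A$-perfect below $1$, and let $t<d\le n-1$. There is a solid $S$, with $X\subset S\subset X(1)$, such that the following holds. For all $D\subset\R^n$ and $0<\delta<1$ there is a move $h$ of size $C$ for $X$, supported in $D(C)$, with $h(X)\subset S$. It is $(C,\delta/C)$-regular on $X$ and has $\|Dh\|\ge c$ there. Moreover:
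\begin{enumerate}
\item[(a)] if $d=n-1$, then $D\cap\partial S\subset h(X)(C\delta)$;
\item[(b)] if $D=\R^n$, then $N(h(X)\cap B(x,C),\delta)\approx\delta^{-d}$ for every $x\in X$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the solid and its boxes.}
Take a cubical grid of small mesh $\sigma$. Take also a smooth partition of unity indexed by its vertices, consisting of translates of a product of one-variable bumps, each monotone on the two intervals of its support. Let $\chi$ be the sum of the functions indexed by the vertices of the cubes meeting $X$. Then $\chi=1$ on those cubes.

Up to translation, $\chi$ has only finitely many possible restrictions to a grid cube. By Sard's theorem, choose $\theta\in(0,1)$ which is a regular value for all of them on all open faces, of every dimension. Set $S=\{\chi\ge\theta\}$. Then $S\subset X(2\sqrt n\,\sigma)$. Since $X$ has holes, $S$ is a solid when $\sigma=\sigma(A,t)$ is small.

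The part of $\partial S$ in a grid cube is a compact manifold with corners, taken from a finite list. Triangulate it smoothly, divide each simplex into cubes in the usual barycentric way, and thicken along the normals. We obtain smooth embeddings $\Xi_\nu:U\to\R^n$, from a finite list up to translation. Their images, called \emph{boxes}, have disjoint interiors and cover $\partial S$, and $\Xi_\nu^{-1}(S)=U\cap\{x_n\le0\}$. We use only the boxes meeting $D$.

\smallskip\noindent\emph{Step 2: bringing the set into each box.}
The points $p_\nu=\Xi_\nu(-e_n/8)$ are uniformly separated. On a grid cube, $\chi$ is monotone in each variable. So $p_\nu$ can be joined to a vertex, and then to $X$, by a polygonal path with boundedly many segments along which $\chi$ does not decrease. This path stays at distance at least $c$ from $\partial S$.

By perfectness we can choose the endpoints $x_\nu\in X$ so that all the points $x_\nu,p_\nu$ are uniformly separated. Reroute each path around the other marked points, and push $x_\nu$ to $p_\nu$ by a diffeomorphism supported near the path, with bounded $C^2$ norm and bounded inverse derivative. The supports fall into boundedly many disjoint families. The composition $h_0$ therefore obeys bounds of the same kind. Each set $X_\nu=\Xi_\nu^{-1}(h_0(X))$ is $C$-good and lies in $\{x_n\le-c\}$.

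\smallskip\noindent\emph{Step 3: branching.}
Put $\beta=2^{-(n-1)/d}$, and choose $J$ with $\beta^J\approx\delta$. For a word $I=i_1\dots i_j$ write $T_I=T_{i_1}\circ\dots\circ T_{i_j}$. Apply Lemma~\ref{lem:branch} to $X_\nu$, then in each $T_i(U)$, and so on for $J$ levels. Let $F_j$ be the composition of the first $j$ levels. Define $h$ to be $h_0$ followed by $\Xi_\nu\circ F_J\circ\Xi_\nu^{-1}$ in each box. The set $F_J(X_\nu)$ lies in $\mathbb H$ and meets every $T_I(B)$ with $|I|=J$. This gives $h(X)\subset S$, part (a), and the lower bound in (b).

For $x\in X_\nu$, let $j\le J$ be the largest index such that $F_j(x)\in T_I(B)$ for some $|I|=j$, and put $j=0$ if there is none. If $j\ge1$, Lemma~\ref{lem:branch}(b) shows that $F_{j-1}^{-1}$ is a contracting similarity on $B(F_{j-1}(x),\beta^{j-1}/10)$. By Lemma~\ref{lem:branch}(a), $F_k(x)_n\le-c\beta^j$ for all $k>j$. The map $F_{k+1}\circ F_k^{-1}$ is supported in $\{|x_n|\le\beta^k\}$. So near $x$, the map $F_J$ is an expanding similarity followed by a bounded number of maps which are tame at scale $\beta^j$. This proves the regularity of $h$ and the bound $\|Dh\|\ge c$.

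Likewise, the points with given $j$ and $I$ end up in a $C$-Lipschitz image of a thin set of diameter $C\beta^j$. Since $d>t$,
\[
N(F_J(X_\nu),\delta)\le C\sum_{j\le J}\beta^{-jd}(\beta^j/\delta)^t\le C\delta^{-d}.\qedhere
\]
\end{proof}

\section{The inductive construction}\label{sec:ind}

\subsection{Preparing the set}

\begin{proposition}\label{prop:prep}
There are $\sigma>0$ and a sequence of values $\delta\to0$ for which the following holds. If $f$ is standard at scale $1$, there is a move $h$ of size $1$ for $f(E)$ such that $h\circ f$ is standard at scale $\delta$, and $X=h(f(E))$ has these properties.
\begin{enumerate}
\item[(a)] For $x\in X$ and $\delta\le r\le R\le1$,
\[
c(R/r)^{t_0}\le N(X\cap B(x,R),r)\le C(R/r)^{t_0+2\eps}.
\]
\item[(b)] Each unit lattice cube $Q$ contains a ball $B(p_Q,2\sigma)$ missing $X$. The map $g$ given by radial projection from $p_Q$ in each $Q$ satisfies $m_g(X,r)\le C$ for $\delta\le r\le1$.
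\end{enumerate}
\end{proposition}

\begin{proof}
By (R3) we can choose holes $B(p_Q,4\sigma)\subset Q\setminus f(E)$. As before, modify $g$ in the balls $B(p_Q,\sigma)$ to make it Lipschitz. Put $d=t_0+\eps$, let $M$ be large, and start from $f_0=f$ and a small constant $w_0$.

Suppose $f_j$ is standard at scale $w_j$. Apply Proposition~\ref{prop:screen}(b) to $f_j(E)$, with unit of length $w_j$ and with $1/M$ in place of $\delta$. Next apply Lemma~\ref{lem:LLL} with $w=w_j$, $\kappa=1/4$, $\Lambda=CM^d$ and $\theta=CM^{1-n}$. By (R2), the resulting map is $(C,w_j/(CM))$-regular on $E$. Proposition~\ref{prop:reset} then gives $f_{j+1}$, standard at scale $w_{j+1}=cw_j/M$. None of these constants depends on $M$. The moves have total size $Cw_0$, which we make smaller than $\sigma$.

The numbers $m_j=m_g(f_j(E),w_j)$ satisfy
\[
m_{j+1}\le CM^{d-(n-1)}m_j+C(M).
\]
They are therefore bounded when $M$ is large. Stop at any $\delta=w_J$. Since $d_H(X,f_j(E))\le Cw_j$, we obtain (b).

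For $j<J$ and $x\in X$, Proposition~\ref{prop:screen}(b) gives $N(X\cap B(x,w_j),w_{j+1})\le CM^d$. It also gives $cM^d$ points of $X\cap B(x,C'w_j)$ at mutual distances at least $10C'w_{j+1}$, with $c,C'$ independent of $M$. Iterating these two bounds proves (a), once $M^\eps$ is large enough to absorb the constants.
\end{proof}

\subsection{One generation}
Divide the open $(n-1)$-dimensional faces of $\Sigma$ into Whitney cubes $W$, of side $\ell_W$, with $2\ell_W\le\dist(W,\Sigma')\le C\ell_W$. Here $\partial W$ denotes the boundary within the face. For a constant $C_1$, define
\begin{equation}\label{eq:Z}
\eta(\ell)=\ell^\tau\delta^{1-\tau},\qquad Z=\Sigma'(C_1\delta)\cup\bigcup_{\ell_W\ge\delta}\Bigl(W(C_1\delta)\cap(\partial W)\bigl(C_1\eta(\ell_W)\bigr)\Bigr).
\end{equation}
Thus $Z$ is a network of flat ribbons. We fold in Whitney cubes, and not in whole faces, because walls meeting along $\Sigma'$ would otherwise shield each other.

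\begin{proposition}\label{prop:block}
There are $C_1>1>c_1>0$ such that the following holds for small $\delta$ in the above sequence. Let $f$ be standard at scale $1$ and let $D\subset\R^n$. There are a solid $S$ and a move $h$ of size $C_1$ for $f(E)$ such that $h\circ f$ is standard at scale $c_1\delta$. With $\Gamma=D\cap\partial S$, every compact $K$ with $d_H(K,h(f(E)))\le\delta$ satisfies:
\begin{enumerate}
\item[(a)] if $x\in K\setminus\Gamma(C_1)$, then $x\in Z$ and $N(K\cap B(x,C_1),\delta)\ge c\delta^{-t_0}$;
\item[(b)] $\partial S\cap\Gamma(1)\subset K(C_1\delta)$;
\item[(c)] if $x\in K$ and $B(x,C_1)\subset D$, then $x\in S(C_1\delta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:prep}. By its part (a) and (R3), the set $X$ is $(C,t_0+2\eps)$-thin and $C$-perfect below $1$. Let $S$ be the solid of Proposition~\ref{prop:screen}. Perform the move of that proposition with $d=n-1$ and with $\Gamma(1)$ in place of $D$. It is supported in $\Gamma(C')$, say.

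Call a unit lattice cube \emph{free} if it misses $\Gamma(C'+1)$. Apply Lemma~\ref{lem:compress} in every free cube meeting $X$. The compressed set lies within $C''\delta$ of $g(X)\subset\Sigma$. By both parts of Proposition~\ref{prop:prep}, $g(X)$ is $(C,t_0+2\eps)$-thin on $[\delta,1]$.

Now consider the Whitney cubes $W$ with $\ell_W\ge2C''\delta$ in the faces shared by two free cubes. The prisms $W\times[-\ell_W,\ell_W]$ have disjoint interiors. In each prism meeting the compressed set, apply Lemma~\ref{lem:fold}, rescaled, with parameter $C''\delta/\ell_W$. For $Y$ take the projection to $W$ of the part of the set in the prism, together with $\partial W$. This is allowed because $n-2<t_0+2\eps<n-2+\tau$.

The compressions and foldings together form a map which is $(C,\delta)$-tame on the set. By (R1), it keeps $\delta$-separated points $c\delta$-separated. By (R2), the composition of all the maps so far is $(C,c\delta)$-regular on $E$. We finish with Proposition~\ref{prop:reset}, which moves points by at most $\delta$.

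For large $C_1$, part (a) follows from Lemma~\ref{lem:fold} and the lower bound in Proposition~\ref{prop:prep}(a). Part (b) follows from Proposition~\ref{prop:screen}(a). For (c), note that a point $y\in S$ with $\overline B(y,1)\subset D$ lies in $\Gamma(1)$, and so in no free cube.
\end{proof}

\subsection{The limiting map}
Normalize $\diam E=1$, and set
\[
T=100L_0^2C_1,\qquad\lambda=c_1\delta/T,\qquad r_k=r_0\lambda^k,
\]
where $r_0\le1/(10T)$ is as small as we like. Note that $\lambda\approx\delta$. Let $D_0,D_1,\dots$ be arbitrary subsets of $\R^n$, and let $f_0=\id$. Suppose $f_k$ is standard at scale $Tr_k$. Apply Proposition~\ref{prop:block} with unit of length $r_k$ and with $D=D_k$. The new map $f_{k+1}=h_k\circ f_k$ is standard at scale $Tr_{k+1}$.

\begin{lemma}\label{lem:qc}
The maps $f_k$ converge uniformly to a $C(\delta)$-quasiconformal homeomorphism $f$, and $K=f(E)$ satisfies $d_H(K,f_k(E))\le2C_1r_k$.
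\end{lemma}

\begin{proof}
Convergence and the last estimate hold because $h_k$ has size $C_1r_k$. Let $U_k=f_k(E)(4C_1r_k)$. These sets decrease, and $h_k$ is supported in $U_k$. By (R1), $f_k^{-1}$ has distortion at most $3L_0$ on $U_k$. If $f_k(z)\notin U_k$ for the first time at step $k\ge1$, then $H(Df_k(z))\le3L_0H(h_{k-1})$, and the later moves are the identity near $f_k(z)$. Points outside $U_0$ never move. Thus $H(f_k)\le C(\delta)$ for all $k$. A nonconstant uniform limit of uniformly quasiconformal maps of $\R^n$ is quasiconformal \cite{Vai}.
\end{proof}

We call any such $K$ a \emph{limit set}. Since $2C_1r_{k+1}\le\delta r_k$, it satisfies Proposition~\ref{prop:block}(a)--(c) in every generation.

\section{Estimates for the potential}\label{sec:pot}

In this section $K$ is a limit set and $\delta$ is sufficiently small. Capacity refers to the kernel $|x|^{2-n}$.

\subsection{Capacity density}

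\begin{lemma}\label{lem:cap}
For $x\in K$ and $k\ge0$, we have $\capa(K\cap B(x,Cr_k))\ge\delta^{4\eps}r_k^{n-2}$.
\end{lemma}

\begin{proof}
Take $r_k=1$. The ribbons of $Z$ with $\ell_W\approx\ell$ meet a ball of radius $\rho\ge\delta$ in a set covered by $C(\rho/\delta)^{n-2}(\ell/\delta)^\tau$ balls of radius $\delta$. Summing over dyadic $\ell\le1$,
\begin{equation}\label{eq:countZ}
N(Z\cap B(z,\rho),\delta)\le C\rho^{n-2}\delta^{-t_0-3\eps}.
\end{equation}
For a suitable $C_2\ge1$ there is a $10C_2\lambda$-separated set $P\subset K\cap B(x,C_2)$ with
\[
\#P\ge c\delta^{-t_0},\qquad\#(P\cap B(z,\rho))\le C\delta^{-3\eps}\rho^{n-2}\,\#P\quad(\rho\ge\lambda).
\]
If $x\notin\Gamma(2C_1)$, this follows from Proposition~\ref{prop:block}(a) and \eqref{eq:countZ}. Otherwise, by Proposition~\ref{prop:block}(b), we can take $P$ close to a $C\delta$-net of a piece of $\partial S$ of fixed size.

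Repeat this around each point of $P$ in the next generation, and so on, dividing the mass equally each time. We get a probability measure $\nu$ on $K\cap B(x,2C_2)$. A point chosen at the $j$-th step carries mass at most $(C\delta^{t_0})^j\le2^{-j}\lambda^{j(n-2)}$, because $t_0>n-2$. By separation,
\[
\nu(B(z,\rho))\le C2^{-j}\delta^{-3\eps}\rho^{n-2}\qquad(\lambda^{j+1}\le\rho<\lambda^j).
\]
So the potential of $\nu$ is at most $C\delta^{-3\eps}\log(1/\delta)\le\delta^{-4\eps}$.
\end{proof}

In particular $K$ is regular for the Dirichlet problem. Let $u=u_K$ be $1$ minus its capacitary potential. It is continuous and subharmonic in $\R^n$, harmonic off $K$, and zero on $K$.

\subsection{Fast decay behind a screen}
Put $R_\delta=\delta^{-5\eps}$.

\begin{lemma}\label{lem:upper}
If $x\in K$ and $B(x,2R_\delta r_k)\subset D_k$, then
\[
\sup_{B(x,R_\delta r_{k+1})}u\le\lambda^\alpha\sup_{B(x,R_\delta r_k)}u.
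\]
\end{lemma}

\begin{proof}
Take $r_k=1$, and normalize so that $\sup_{B(x,R_\delta)}u=1$. Let $b(r)$ be the supremum of $u$ on $\partial S\cap B(x,r)$. Using the tangent ball on the opposite side of $\partial S$ as a barrier,
\begin{equation}\label{eq:barrier}
u(z)\le b(|z-x|+2)+C\dist(z,\partial S),\qquad|z-x|\le R_\delta-2.
\end{equation}
Let $y\in\partial S\cap B(x,R_\delta)$. By Proposition~\ref{prop:block}(b) and Lemma~\ref{lem:cap} for generation $k+1$, Brownian motion from $y$ hits $K$ before leaving $B(y,C\delta)$ with probability at least $c\delta^{4\eps}$. With \eqref{eq:barrier}, this gives
\[
b(r)\le(1-c\delta^{4\eps})\bigl(b(r+3)+C\delta\bigr),\qquad r\le R_\delta-3.
\]
Iterating, $b_*:=b(R_\delta/2)\le C\delta^{1-4\eps}+\exp(-c\delta^{-\eps})$.

The function $v=(u-b_*)^+\mathbf 1_S$ is subharmonic in $B(x,R_\delta/2)$. Every ball $B(z,3)$ with $z\in S$ contains a ball of radius $c$ outside $S$, so $v(z)\le(1-c)\sup_{B(z,3)}v$. Hence $u\le b_*+e^{-cR_\delta}$ on $S\cap B(x,1)$.

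By Proposition~\ref{prop:block}(c), each point of $B(x,R_\delta\lambda)\setminus S$ lies within $CR_\delta\delta$ of $\partial S$, and we apply \eqref{eq:barrier} there. Altogether $u\le C\delta^{1-5\eps}$ on $B(x,R_\delta\lambda)$. By \eqref{eq:exp}, this is at most $\lambda^\alpha$ for small $\delta$.
\end{proof}

\subsection{Slow decay near the ribbons}
For $x\in Z$ put $d_x=\max\{\delta,\dist(x,\Sigma')\}\le1$.

\begin{lemma}\label{lem:smallcap}
For each $\kappa>0$ there is $C_\kappa$ such that $\capa(Z\cap\overline B(x,R))\le\kappa R^{n-2}$ whenever $x\in Z$ and $C_\kappa\eta(d_x)\le R\le1$.
\end{lemma}

\begin{proof}
Note that $R\ge C_\kappa\delta$. A ribbon meeting the ball has $\ell_W\le C\max\{d_x,R\}$, so its width is at most $CC_\kappa^{\tau-1}R$. The ribbons with $\ell_W\le\sigma R$ lie in $\Sigma'(C\sigma R)$. At most $C(\sigma)$ other ribbons meet the ball, and each lies along boundedly many $(n-2)$-planes. Such planes are polar, so the part of the $\theta R$-neighborhood of one of them in the ball has capacity $o(R^{n-2})$ as $\theta\to0$. Choose first $\sigma$ small and then $C_\kappa$ large.
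\end{proof}

\begin{lemma}\label{lem:lower}
There is $C_3$ with the following property. For $x\in K$, let
\[
I_k(x)=\sup\{u(p):|p-x|\le C_3r_k,\ \dist(p,K)\ge r_k/4\}.
\]
If $B(x,4C_3r_k)\cap D_k=\varnothing$, then such points $p$ exist and $I_{k+1}(x)\ge\lambda^\alpha I_k(x)$.
\end{lemma}

\begin{proof}
Take $r_k=1$ and $C_3\ge C_1+n$. Then $K\cap B(x,3C_3)\subset Z\subset\Sigma(C_1\delta)$, so the center of a lattice cube containing $x$ is an admissible $p$. Fix any admissible $p$. Let $w(z)$ be the probability that Brownian motion from $z$ reaches $B(p,\frac18)$ before $K\cup\partial B(x,3C_3)$. By Harnack's inequality and the maximum principle, $u\ge c\,u(p)\,w$. The function $w$ is subharmonic in $B(x,\frac18)$. Write $\overline w(R)$ for its mean on $\partial B(x,R)$.

\smallskip\noindent\emph{Step 1: scales above the width of the ribbon.}
Let $w_0$ be defined like $w$ but without $K$, so $w_0(x)\ge c$. By Lemma~\ref{lem:smallcap}, $\capa(Z\cap B(x,3C_3))\to0$ as $\delta\to0$. Hence $\overline w(\frac1{16})$ and $\overline w(\frac1{32})$ both equal $w_0(x)-o(1)$.

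For $R\le\frac1{32}$, the harmonic extension of $w|_{\partial B(x,R)}$ is at most $C_n\overline w(2R)$. It therefore exceeds $w$ by at most $C_n\overline w(2R)$ times the capacitary potential of $K\cap\overline B(x,R)$. Averaging over $\partial B(x,R/2)$ gives
\[
\overline w(R/2)\ge\overline w(R)-C_n\kappa\,\overline w(2R),\qquad C_\kappa\eta(d_x)\le R\le\tfrac1{32}.
\]
Fix $\kappa$ with $1-2C_n\kappa\ge2^{-\eps}$. By induction, $\overline w(R/2)\ge2^{-\eps}\overline w(R)$ for dyadic $R$ in this range. Let $R_0$ be the smallest such $R$. Then $\overline w(R_0)\ge c\delta^\eps$, and $w\le C_n\overline w(R_0)$ on $\partial B(x,R_0)$. So $w\ge\overline w(R_0)/2$ on a fixed fraction of this sphere. In particular there is $z$ with
\[
|z-x|=R_0,\qquad\dist(z,\Sigma)\ge c_nR_0,\qquad w(z)\ge c\delta^\eps.
\]
We take $C_\kappa$ so large that $c_nR_0\ge10C_1\delta$.

\smallskip\noindent\emph{Step 2: scales below the width of the ribbon.}
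If $d_x\le10R_0$, then $d_x\le20C_\kappa\eta(d_x)$. This forces $d_x\le C\delta$ and $R_0\le C\delta$, and we put $p'=z$.

Otherwise $B(x,5R_0)$ meets exactly one hyperplane of $\Sigma$, and $K\cap B(x,4R_0)$ lies within $C_1\delta$ of it. Let $p'$ be the point at distance $2C_1\delta$ from this hyperplane, on the normal through $x$ and on the same side as $z$. Harnack's inequality and Hopf's lemma in a half-ball give
\[
w(p')\ge c\,(\delta/R_0)\,w(z)\ge c\delta^\tau w(z).
\]

In both cases $\dist(p',K)\ge\delta$, $|p'-x|\le C_4\delta$ and $u(p')\ge c\delta^{\tau+\eps}u(p)$. The constant $C_4$ does not depend on $C_3$, so we may take $C_3\ge C_4T/c_1$. Then $p'$ is admissible for $I_{k+1}(x)$. By \eqref{eq:exp}, $c\delta^{\tau+\eps}\ge\lambda^\alpha$ for small $\delta$.
\end{proof}

\section{Choosing the screens and identifying harmonic measure}\label{sec:end}

Fix $\delta$ so small that all the preceding statements hold and $R_\delta\ge4C_1$. Constants may now depend on $\delta$ and $r_0$, but not on the sets $D_k$.

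\subsection{Stability of the potential}
The complement of $E$ is a uniform domain, that is, it has corkscrew points and Harnack chains at all scales. Indeed, $E$ has holes. Moreover, any projection of $E(\sigma R)\cap B(x,R)$ to a hyperplane has measure at most $C\sigma^{n-1-t_0}R^{n-1}$. So two holes of size comparable to $R$ in $B(x,R)$ are joined by a segment at distance $cR$ from $E$ (as in \cite[Section 2]{DFM}).

Uniformity is invariant under quasiconformal maps of $\R^n$. By Lemmas~\ref{lem:qc} and~\ref{lem:cap}, the complements of all limit sets are therefore uniform domains satisfying the capacity density condition, with common constants.

For $x\in K$, let $A(x,r)$ denote a point with $\dist(A(x,r),K)\ge r$ and $|A(x,r)-x|\le Cr$. For some $\gamma>0$ and all $0<\rho\le r\lesssim1$, we have the standard estimates
\begin{align}
\sup_{B(x,\rho)}u&\le C(\rho/r)^\gamma\,u(A(x,r)),\label{eq:holder}\\
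\omega^z(K\setminus B(x,Cr))&\le C\,u(z)/u(A(x,r)),\qquad z\in\overline B(x,r)\setminus K.\label{eq:bhp}
\end{align}
The first combines boundary H\"older continuity \cite[Chapter 6]{HKM} with the Carleson estimate \cite{Aik2}. The second is the boundary Harnack principle for uniform domains \cite[Theorem 1]{Aik}, applied to $u$ and to the harmonic function on the left. By \eqref{eq:holder} and Harnack's inequality, $\sup_{B(x,r)}u\approx u(A(x,r))$, and this quantity is doubling in $r$.

The next lemma says that later generations change the potential at the present scale only by a bounded factor.

\begin{lemma}\label{lem:stable}
Let $K,K'$ be limit sets with $d_H(K,K')\le r$. If $x\in K$, $x'\in K'$ and $|x-x'|\le r$, then $\sup_{B(x,r)}u_K\approx\sup_{B(x',r)}u_{K'}$.
\end{lemma}

\begin{proof}
Write $u,u'$ for the two functions, and let $R=Mr$ with $M$ a large constant. By symmetry and doubling, it suffices to bound the finite number
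\[
b=\sup\{u'(z)/u(z):\dist(z,K)\ge R\}.
\]
We may assume $R\le1$. For $y\in K$, estimate \eqref{eq:holder} for $K'$ gives
\[
u'(y)\le CM^{-\gamma}u'(A(y,R))\le CM^{-\gamma}b\,u(A(y,R)).
\]
The function $u'-u$ is subharmonic off $K$ and vanishes at infinity. Hence
\[
u'(z)\le u(z)+CM^{-\gamma}b\int_Ku(A(y,R))\,d\omega^z(y).
\]
We claim that the integral is at most $Cu(z)$ when $\rho=\dist(z,K)\ge R$. This is clear for $\rho\ge1$. Otherwise let $z_0\in K$ be nearest to $z$. Where $|y-z_0|\approx2^j\rho$, the integrand is at most $C2^{-j\gamma}u(A(z_0,2^j\rho))$, by \eqref{eq:holder}. By \eqref{eq:bhp}, this region has harmonic measure at most $Cu(z)/u(A(z_0,2^j\rho))$. Where $|y-z_0|\lesssim\rho$, the integrand is at most $Cu(z)$. Summing over $j$ proves the claim.

Thus $b\le1+CM^{-\gamma}b$, and $b\le2$ for large $M$.
\end{proof}

\subsection{Closing the induction}
We now choose the sets $D_k$. Suppose $f_k$ has been constructed. Let $K^k$ be a limit set obtained by continuing from $f_k$ with $D_j=\varnothing$ for all $j\ge k$. Define
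\[
D_k=\bigcup\Bigl\{B(y,3R_\delta r_k):y\in K^k,\ \sup_{B(y,r_k)}u_{K^k}>r_k^\alpha\Bigr\},
\]
and use this set to construct $f_{k+1}$. Let $K$ be the resulting limit set, and $u=u_K$.

\begin{proposition}\label{prop:growth}
For $x\in K$ and $0<r\le1$, we have $\sup_{B(x,r)}u\approx r^\alpha$.
\end{proposition}

\begin{proof}
Put $a_k=r_k^{-\alpha}\sup_{B(x,r_k)}u$. By doubling, $a_0\approx1$ and $a_{k+1}\approx a_k$. Since $d_H(K,K^k)\le4C_1r_k$, Lemma~\ref{lem:stable} and doubling give a constant $C_*$ such that
\[
a_k>C_*\ \Longrightarrow\ B(x,2R_\delta r_k)\subset D_k,\qquad
a_k<C_*^{-1}\ \Longrightarrow\ B(x,4C_3r_k)\cap D_k=\varnothing.
\]

Consider a maximal run of consecutive indices with $a_k>C_*$. At its first index, $a_k\le C$. Along the run, $r_k^{-\alpha}\sup_{B(x,R_\delta r_k)}u$ does not increase, by Lemma~\ref{lem:upper}. This quantity is comparable to $a_k$, so $a_k\le C$ throughout the run.

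Likewise, along a maximal run with $a_k<C_*^{-1}$, the quantity $r_k^{-\alpha}I_k(x)$ is comparable to $a_k$ and does not decrease, by Lemma~\ref{lem:lower}. So $a_k\ge c$ throughout. Thus $a_k\approx1$ for all $k$, and doubling covers the other radii.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $u(z)=1-\int|z-y|^{2-n}\,d\mu(y)$, so that $\mu=\capa(K)\,\omega^\infty$. Let $x\in K$. Since $u(x)=0$, the mean of $u$ on $\partial B(x,r)$ is
\[
\overline u(r)=(n-2)\int_0^r\mu(B(x,\rho))\,\rho^{1-n}\,d\rho.
\]
By subharmonicity and Proposition~\ref{prop:growth}, $\overline u(r)\approx r^\alpha$ for $r\le2$. The upper bound gives $\mu(B(x,r))\le Cr^{n-2}\overline u(2r)\le Cr^s$. So the range $\rho\le\sigma r$ contributes at most $C(\sigma r)^\alpha$ to the integral. For a small fixed $\sigma$, the lower bound now gives $\mu(B(x,r))\ge cr^s$.

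By the usual covering argument, $K$ is $s$-Ahlfors regular and $\mu\approx\Hs|_K$. The map $f$ is quasiconformal by Lemma~\ref{lem:qc}. It is supported in $E(4C_1r_0)$ and satisfies $|f-\id|\le2C_1r_0$, where $r_0$ is arbitrarily small.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:class}]
Suppose $K=f(E)$ is $s$-Ahlfors regular and satisfies \eqref{eq:main}, with $s\ne n-1$. Then $K$ is nonpolar, so $s>n-2$. Also $K=\partial\Omega$, so $s<n-1$ by the theorems of Azzam and Bourgain quoted in the introduction. Moreover $s=\dim_AK\ge\dim_{QC}E$, and $E$ is uniformly perfect because $K$ is. Conversely, if $E$ is uniformly perfect and $s$ lies strictly between the stated endpoints, apply Theorem~\ref{thm:main} to a quasiconformal image of $E$ of Assouad dimension less than $s$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:top}]
For (a), take $E=\mathbb S^{n-2}$.

For (b), necessity holds because topological dimension is at most Hausdorff dimension. Conversely, divide a cube of $\R^3$ into $m^3$ equal cubes, keep the $12m-16$ cubes touching its edges, and iterate. The limit is a Menger curve \cite{And}, so it contains a copy of every one-dimensional metric continuum. Its Assouad dimension is $\log(12m-16)/\log m$, which is less than $s$ for large $m$. Continua with more than one point are uniformly perfect, so Theorem~\ref{thm:main} applies to that copy.

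For (c), Assouad's theorem \cite{Ass} gives a quasisymmetric embedding of the space into some $\R^m$. Apply Theorem~\ref{thm:main} in $\R^{m+2}$.
\end{proof}

\end{document}
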